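\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\T{{\mathbb T}}
\def\d{\,{\rm d}}
\def\Hi{\mathcal H}
\def\E{\mathcal E_\gamma}
\def\B{\mathcal B}
\def\PP{\mathcal P}
\def\ba{\mathbf a}

\begin{document}
\title[Global stabilization of water waves with constant vorticity]
{Global existence and sharp stabilization of gravity-capillary water waves with constant vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study periodic gravity-capillary waves of finite depth with constant vorticity $\gamma$, damped by the surface pressure $\chi\eta_t$. The cut-off $\chi$ is any smooth nonnegative function that is not identically zero. We prove that small initial data in $H^{s+1/2}\times H^s$, $s>2$, generate unique global solutions. These are smooth for positive time and decay in every Sobolev norm at the exact rate of the linearized problem. We also prove that every bounded solution, of any size, approaches the set of steady waves, provided its surface stays away from the bed. For $\gamma=0$ this gives exponential decay with no smallness assumption. For large $|\gamma|$ the amplitude threshold for decay is of order exactly $\gamma^{-2}$. The proofs rest on a paradifferential multiplier and on a unique continuation theorem for the nonlinear equations.
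\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the damping of two-dimensional waves on a layer of ideal fluid of mean depth $h$ over a flat bed. The flow has constant vorticity $\gamma\in\R$, and the restoring forces are gravity $g>0$ and surface tension $\kappa>0$. In the variables of Zakharov and Craig--Sulem \cite{Zakharov68,CraigSulem93}, extended to constant vorticity in \cite{CIP08,Wahlen07}, the motion on $\T=\R/(2\pi\mathbb Z)$ obeys
\begin{equation}\label{WW}
\begin{cases}
\eta_t=G(\eta)\psi+\gamma\eta\eta_x,\\[1mm]
\psi_t+g\eta+N(\eta)\psi-\kappa H(\eta)-\gamma\eta\psi_x-\gamma\partial_x^{-1}G(\eta)\psi=-P_{\rm ext}.
\end{cases}
\end{equation}
The operators are recalled in Section~\ref{S-model}. The external pressure is the feedback
\begin{equation}\label{feedback}
P_{\rm ext}=\chi(x)\eta_t,\qquad \chi\in C^\infty(\T),\quad\chi\ge0,\quad\chi\not\equiv0.
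\end{equation}

Without external pressure the Cauchy problem is well understood locally in time; see \cite{Lannes05,Lannes13}. For irrotational waves with surface tension, Alazard, Burq and Zuily \cite{ABZ11} solved it in $H^{s+1/2}\times H^s$ for $s>5/2$, and found a local gain of $1/4$ derivative on the real line. Capillary waves with constant vorticity are treated in \cite{Wan24}. On the torus, Berti, Maspero and Murgante \cite{BMM24} obtained almost global existence of small smooth solutions for almost every $\kappa$.

A localized pressure can be used to generate waves \cite{ABH18,Zhu20} or to absorb them. For $\gamma=0$, Alazard \cite{Alazard17} proved that the feedback $\chi\eta_t$ makes the energy of even solutions decay exponentially, as long as they exist and satisfy explicit bounds on the elevation and the slope. His cut-off has the form $\chi=1-m_x$ for a special multiplier $m$ with $\kappa\|m_{xx}\|_{L^\infty}^2\le g$. In \cite[Section~2.1]{Alazard17} he also announced a lifespan of order $1/\varepsilon$ for data of size $\varepsilon$. Conditional decay results for gravity waves and hydroelastic waves are in \cite{Alazard18,LY26}. For a different damping law, Moon proved local well-posedness \cite{Moon1} and studied the lifespan of a model equation \cite{Moon2}; linear models are analyzed in \cite{AMW23}.

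The closest work is that of Ding and Zhao \cite[Theorem~4.11]{DZ26}, who allow any $\gamma$ and drop evenness. They keep the form of the cut-off and the condition on $m_{xx}$. They prove that the energy, which is comparable to the squared $H^1\times H^{1/2}$ norm, decays exponentially for as long as the solution exists and stays small in $H^{s+1/2}\times H^s$, $s>5/2$. Since the energy does not control the latter norm, this leaves open whether small waves are actually stabilized.

We answer this question, and we determine when the smallness can be dropped. Put
\[
\varrho(t)=(1+t)^de^{-\alpha t},
\]
where $-\alpha<0$ is the spectral abscissa of the linearized damped operator and $d+1$ is the size of its largest Jordan block on the line $\operatorname{Re}\lambda=-\alpha$. The main results are Theorems~\ref{Thm-small} and~\ref{Thm-large}. They hold for every $s>2$ and every cut-off in \eqref{feedback}, with no relation between $\chi$, $g$ and $\kappa$.
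\begin{itemize}
\item \emph{Unconditional stabilization.} Data that are small in $H^{s+1/2}\times H^s$ generate a unique global solution. It is smooth for $t>0$, and all its Sobolev norms are $O(\varrho(t))$ as $t\to\infty$.
\vspace{1mm}
\item \emph{The optimal rate.} There are arbitrarily small solutions whose norm is bounded below by a positive multiple of $\varrho(t)$.
\vspace{1mm}
\item \emph{Waves of any size.} A global solution that stays bounded, and away from the bed, approaches the set of steady waves. Nonflat steady waves are the only obstruction to uniform exponential decay, and there are none if $\gamma=0$.
\vspace{1mm}
\item \emph{The amplitude threshold.} For large $|\gamma|$, solutions that stay of size at most $c\gamma^{-2}$ decay, and there are steady waves of size at most $C\gamma^{-2}$.
\end{itemize}

The smoothing has a simple cause. A wave of frequency $j$ reaches the damped zone in a time of order $|j|^{-1/2}$, so the system behaves like a parabolic equation of order $1/2$. Smoothing by a localized damping of positive order was found by Aloui \cite{Aloui08} for the Schr\"odinger equation, and was used by Linares and Rosier \cite{LR15} to stabilize the Benjamin--Ono equation. We obtain it for the quasilinear system \eqref{WW} by combining the paralinearization and symmetrization of \cite{AM09,ABZ11} with a multiplier of the type used by Doi \cite{Doi96}.

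For large solutions we follow the compactness--uniqueness scheme of \cite{DLZ03}. It requires unique continuation for the nonlinear equations from the sole condition that $\eta_t=0$ on an interval. The linearized statement is \cite[Proposition~4.7]{DZ26}, and the nonlinear result of Kirkeby \cite{Kirkeby24} concerns waves at rest on an open set. In our situation the fluid may slide along the fixed part of the surface, and a different argument is needed.

Section~\ref{S-model} sets up the problem and estimates the Dirichlet--Neumann operator. Section~\ref{S-mult} constructs the multiplier and solves the Cauchy problem locally in time. Section~\ref{S-UC} treats unique continuation and steady waves. The main theorems are stated and proved in Section~\ref{S-decay}.

\section{Governing equations and energy}\label{S-model}

\subsection{Formulation of the model}

The fluid occupies $D_\eta=\{x\in\T,\ -h<y<\eta(t,x)\}$ and has velocity $(\Phi_x-\gamma y,\Phi_y)$. Here $\Phi$ is harmonic, $\Phi=\psi$ on the surface and $\Phi_y=0$ on the bed. The operators in \eqref{WW} are $G(\eta)\psi=(\Phi_y-\eta_x\Phi_x)|_{y=\eta}$ and
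\[
N(\eta)\psi=\frac12\psi_x^2-\frac{(G(\eta)\psi+\eta_x\psi_x)^2}{2(1+\eta_x^2)},\qquad
H(\eta)=\partial_x\Bigl(\frac{\eta_x}{\sqrt{1+\eta_x^2}}\Bigr).
\]
Smooth solutions of \eqref{WW} correspond to solutions of the Euler equations whose pressure $P$ equals $P_{\rm ext}-\kappa H(\eta)$ on the surface.

We write $\langle f\rangle$ for the mean of $f$, $\Pi f=f-\langle f\rangle$, and $(\cdot,\cdot)$ for the $L^2(\T)$ pairing. The Fourier multipliers $\partial_x^{-1}$, $\Lambda^m$ and $\Hi=\partial_x^{-1}\Lambda$ have symbols $(ij)^{-1}$, $|j|^m$ and $-i\operatorname{sgn}j$ for $j\ne0$, and annihilate constants. Thus $G_0:=G(0)=\Lambda\tanh(h\Lambda)$. With $H^r_0$ the Sobolev space of functions of zero mean, set
\begin{gather*}
X^r=H_0^{r+1/2}\times H_0^r,\qquad \|(\eta,\psi)\|_r^2=\|\Lambda^{r+1/2}\eta\|_{L^2}^2+\|\Lambda^r\psi\|_{L^2}^2,\\
\B_M^r=\{(\eta,\psi)\in X^r:\ \|(\eta,\psi)\|_r\le M,\ \eta+h\ge1/M\},\qquad M\ge1/h.
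\end{gather*}
The sets $\B^r_M$ are convex. Throughout the paper we fix
\[
s>2,\qquad\delta=\min\{(s-2)/2,\,1/4\},\qquad s_0=2+\delta<s.
\]

The mean of $\psi$ does not affect the motion and is recovered by an integration in time. We therefore normalize it to zero and write \eqref{WW}--\eqref{feedback} as
\begin{equation}\label{system}
U_t=F(U),\qquad U=(\eta,\psi),
\end{equation}
where, with $W=G(\eta)\psi$,
\[
F_1=W+\gamma\eta\eta_x,\quad
F_2=\Pi\bigl[-g\eta-N(\eta)\psi+\kappa H(\eta)+\gamma\eta\psi_x+\gamma\partial_x^{-1}W-\chi F_1\bigr].
\]

\begin{definition}
A solution on an interval $I$ is a real-valued $U\in C(I;X^s)$ with $\eta>-h$ that satisfies \eqref{system}. A steady wave is a solution independent of time. The set of steady waves is denoted by $\mathcal S$.
\end{definition}

The set $\mathcal S$ does not depend on $\chi$. It contains the flat Couette flow $U=0$.

\subsection{The relative energy}

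The energy relative to the flat Couette flow is
\[
\E=\int_\T\Bigl[\frac12\psi G(\eta)\psi+\frac g2\eta^2+\kappa\bigl(\sqrt{1+\eta_x^2}-1\bigr)+\gamma\psi\eta\eta_x+\frac{\gamma^2}6\eta^3\Bigr]\d x.
\]
Along smooth solutions of \eqref{WW} its derivative is $-(P_{\rm ext},\eta_t)$; see \cite[Proposition~2.2]{DZ26}. Hence
\begin{equation}\label{balance}
\E(t_2)+\int_{t_1}^{t_2}\!\!\int_\T\chi\eta_t^2\d x\d t=\E(t_1).
\end{equation}

We recall what follows from flattening $D_\eta$ and applying the Lax--Milgram theorem. The operator $G(\eta):H^{1/2}\to H^{-1/2}$ is symmetric and depends smoothly on $\eta\in W^{1,\infty}$, $\eta>-h$. For $\psi$ of zero mean,
\begin{equation}\label{variational}
C^{-1}\|\psi\|_{H^{1/2}}^2\le(\psi,G(\eta)\psi)\le C\|\psi\|_{H^{1/2}}^2.
\end{equation}
The bounds depend only on $h$, $\|\eta\|_{W^{1,\infty}}$ and $\min(\eta+h)$. In particular $\E$ is bounded on $\B^2_M$. The next lemma is \cite[Lemma~2.4]{DZ26} with the dependence on $\gamma$ made explicit.

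\begin{lemma}\label{L-coercive}
There are $c_M,C>0$, depending only on $M,g,\kappa,h$, such that
\begin{equation}\label{coercive}
C^{-1}\|U\|_{1/2}^2\le\E(U)\le C\|U\|_{1/2}^2
\end{equation}
for all $U\in\B_M^2$ with $\gamma^2\|\eta\|_{L^\infty}\le c_M$.
\end{lemma}

\begin{proof}
For $\gamma=0$ this follows from \eqref{variational}. The two remaining terms are bounded by $C(|\gamma|+\gamma^2)\|\eta\|_{L^\infty}\|U\|_{1/2}^2$, and $|\gamma|\|\eta\|_{L^\infty}\le C(Mc_M)^{1/2}$.
\end{proof}

\subsection{Estimates for the Dirichlet--Neumann operator}

In two dimensions $G(\eta)-G_0$ is regularizing. We derive the version we need from Cauchy's formula, in the manner of boundary integral methods such as \cite{Ambrose03}.

\begin{lemma}\label{L-DN}
Let $r\ge2$ and $0\le\mu\le5/4$. If $\|\eta\|_{H^{5/2}}\le M$ and $\eta+h\ge1/M$, then
\begin{equation}\label{DN}
\|(G(\eta)-G_0)f\|_{H^{r-2+\mu}}\le C(r,M,h)\|\eta\|_{H^{r+1/2}}\|f\|_{H^\mu}.
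\end{equation}
Moreover, $G(\eta)\in\mathcal L(H^r,H^{r-1})$ depends smoothly on $\eta\in H^{r+1/2}$. Its derivatives are bounded when $\|\eta\|_{H^{r+1/2}}$ and $1/\min(\eta+h)$ are bounded.
\end{lemma}

\begin{proof}
By density we may take $\eta$ and $f$ smooth. Let $\Phi$ be the harmonic extension of $f$, and let $\Psi$ be the conjugate function vanishing on the bed. The trace of $\Phi+i\Psi$ on the surface is $\vartheta=f+i\theta$, with $\theta_x=-G(\eta)f$. Reflect across the bed and apply the map $x+iy\mapsto e^{ix-y}$. This gives a holomorphic function between the curves
\[
Z(x)=e^{ix-\eta(x)},\qquad Z^*(x)=e^{ix+\eta(x)+2h},
\]
with boundary values $\vartheta$ and $\bar\vartheta$. Cauchy's formula on the inner curve reads
\[
\frac{\vartheta(x)}2+\frac1{2\pi i}\,{\rm p.v.}\!\int_\T\frac{\vartheta(x')\d Z(x')}{Z(x')-Z(x)}=\frac1{2\pi i}\int_\T\frac{\bar\vartheta(x')\d Z^*(x')}{Z^*(x')-Z(x)}.
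\]
Introduce
\[
k_1=\frac{Z(x')-Z(x)}{e^{ix'}-e^{ix}},\quad k_2=\frac{Z^*(x')-Z(x)}{e^{ix'+2h}-e^{ix}},\quad
\mathcal K_n\vartheta=\frac1{2\pi i}\int_\T(\log k_n)\,\vartheta'(x')\d x'.
\]
The $|k_n|$ are bounded below in terms of $M$ and $h$, also when $\eta$ is replaced by $\lambda\eta$ with $0\le\lambda\le1$. The logarithms are defined by continuation from $\lambda=0$. After an integration by parts, Cauchy's formula becomes $\Pi_+(\vartheta-e^{-2h\Lambda}\bar\vartheta)=\mathcal K_1\vartheta-\mathcal K_2\bar\vartheta$, where $\Pi_+$ projects on the frequencies $j\ge0$. Its imaginary part gives
\begin{equation}\label{cauchy}
G(\eta)f=G_0f-2(1+e^{-2h\Lambda})^{-1}\partial_x\operatorname{Im}(\mathcal K_1\vartheta-\mathcal K_2\bar\vartheta).
\end{equation}

For $k(x,x')=\sum\hat k(j,l)e^{ijx+ilx'}$, put
\[
[k]_r^2=\sum\frac{(1+|j|+|l|)^{2r+1/2}}{(1+|l|)^{1/2}}|\hat k(j,l)|^2,\qquad |k|_*=\sum(1+|l|)^{1/4}|\hat k(j,l)|.
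\]
Then $|k|_*\le C\|k\|_{H^2(\T^2)}$ and $\|k\|_{H^r(\T^2)}\le C[k]_r$. We also have
\begin{equation}\label{product}
[k\tilde k]_r\le C\bigl([k]_r|\tilde k|_*+|k|_*[\tilde k]_r\bigr).
\end{equation}
Indeed, split the convolution according to which factor has the larger frequency, use $1+|l_1|\le(1+|l_1+l_2|)(1+|l_2|)$, and apply Young's inequality.

The quotient $(e^{inx'}-e^{inx})/(e^{ix'}-e^{ix})$ is, up to sign, a sum of $|n|$ distinct exponentials with $j+l=n-1$ and $|j|+|l|\le|n|+1$. Since $\sum_{|l|\le|n|}(1+|l|)^{-1/2}\le C|n|^{1/2}$ for $n\neq0$, it follows that
\[
\Bigl[\frac{p(x')-p(x)}{e^{ix'}-e^{ix}}\Bigr]_r\le C\|p\|_{H^{r+1/2}}.
\]
Let $k$ be $k_1$ or $k_2$, formed with $\lambda\eta$. The last estimate for $k_1$, and \eqref{product} for $k_2$, give $[k-1]_r+[\partial_\lambda k]_r\le C\|\eta\|_{H^{r+1/2}}$. In particular $k^{-1}$ is bounded in $H^2(\T^2)$, so $|k^{-1}|_*\le C$. From $\partial_\lambda k^{-1}=-k^{-2}\partial_\lambda k$, \eqref{product} and Gronwall's lemma we get $[k^{-1}]_r\le C(1+\|\eta\|_{H^{r+1/2}})$. Integrating $k^{-1}\partial_\lambda k$ in $\lambda$ then yields $[\log k_n]_r\le C\|\eta\|_{H^{r+1/2}}$.

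The weight in $[\,\cdot\,]_r^2$ dominates $(1+|j|)^{2(r-1+\mu)}(1+|l|)^{2(1-\mu)}$. The Cauchy--Schwarz inequality therefore gives
\begin{equation}\label{Kbound}
\|\mathcal K_n\vartheta\|_{H^{r-1+\mu}}\le C\|\eta\|_{H^{r+1/2}}\|\Pi\vartheta\|_{H^\mu}.
\end{equation}
So \eqref{DN} follows from \eqref{cauchy} once we know that $G(\eta):H^\mu\to H^{\mu-1}$ is bounded. This holds for $\mu=1/2$. It follows for $1/2\le\mu\le5/4$ from \eqref{cauchy} and the case $(r,\mu)=(2,1/2)$ of \eqref{Kbound}, and then for $0\le\mu\le1/2$ by symmetry.

Finally, $\eta\mapsto\log k_n$ is smooth from $H^{r+1/2}$ to the algebra $H^r(\T^2)$. Hence $\mathcal K_n$ depends smoothly on $\eta$ in both $\mathcal L(H^{1/2},H^1)$ and $\mathcal L(H^1,H^r)$. The last assertion follows from the smoothness of $G(\eta)$ on $H^{1/2}$ by two applications of \eqref{cauchy}.
\end{proof}

We shall use the functions
\[
B=\frac{W+\eta_x\psi_x}{1+\eta_x^2},\quad V_0=\psi_x-B\eta_x,\quad V=V_0-\gamma\eta,\quad c=\frac\kappa{(1+\eta_x^2)^{3/2}},
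\]
and we write $\ba(U)=(B,V,c)$. The pair $(V_0,B)$ is the trace of $\nabla\Phi$. Since $\Phi_x$ is harmonic and satisfies the bed condition,
\begin{equation}\label{BV}
W=B-V_0\eta_x,\qquad G(\eta)V_0=B_x.
\end{equation}
The shape derivative formula \cite{Lannes05,Lannes13} states that the derivative of $W$ in the direction $(\zeta,\phi)$ is
\begin{equation}\label{shape}
\dot W=G(\eta)(\phi-B\zeta)-\partial_x(V_0\zeta).
\end{equation}
By Lemma~\ref{L-DN}, $F$ is smooth from $\{U\in X^r:\eta>-h\}$ to $X^{r-3/2}$ for $r\ge2$, with bounded derivatives on $\B_M^r$. By \eqref{DN} with $\mu=1$ and Moser's inequalities, every $U\in\B_M^{s_0}\cap X^r$ satisfies
\begin{equation}\label{tame}
\|F(U)\|_{r-3/2}+\|(W,B,V_0,V)\|_{H^{r-1}}+\|c-\kappa\|_{H^{r-1/2}}\le C_{r,M}\|U\|_r.
\end{equation}
In particular, $B,V_0,V$ are bounded in $H^{1+\delta}\subset C^{1/2+\delta}$, and $\eta_x,c$ are bounded in $H^{3/2+\delta}\subset C^{1+\delta}$.

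\section{The multiplier method at high frequency}\label{S-mult}

No smallness is assumed in this section. Constants may depend on $g,\kappa,h,\gamma,\chi$, on the Sobolev indices, and on the bounds $M$ and $K$ below.

\subsection{Paralinearization of the surface equations}

Let $T_af$ be Bony's paraproduct, defined so that the frequency of $a$ is less than half that of $f$. Then $T_af$ has zero mean and $T_a$ commutes with $\Hi$. An operator has order $m$ if it maps $H^r$ to $H^{r-m}$ for every $r$. We use the following standard rules, with their bounds, for real symbols and non-integer $\rho>0$; see \cite[Chapter~2]{BCD11}, \cite[Chapters~5--6]{Metivier08} and, on the torus, \cite{AM09}.
\begin{itemize}
\item[(P1)] $T_a$ has order $0$ if $a\in L^\infty$, and order $\rho$ if $a$ is in the Zygmund space $C_*^{-\rho}$.
\item[(P2)] If $a,b\in C^\rho$, then $T_aT_b-T_{ab}$ and $T_a^*-T_a$ have order $-\rho$. The commutator $[\Lambda^m,T_a]$ has order $m-\rho$ if $\rho<1$. If $1<\rho<2$, it equals $mT_{a_x}\Hi\Lambda^{m-1}$ up to order $m-\rho$.
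\item[(P3)] $\|af-T_af\|_{H^{r+r'-1/2}}\le C\|a\|_{H^r}\|f\|_{H^{r'}}$ if $r+r'>0$ and $r'<1/2$.
\item[(P4)] For $r>0$, $\|ab-T_ab-T_ba\|_{H^{r+\rho}}\le C\|a\|_{C^\rho}\|b\|_{H^r}$. For smooth $\mathcal F$ with $\mathcal F(0)=0$ and vector-valued $a$, $\|\mathcal F(a)-T_{\mathcal F'(a)}a\|_{H^{r+\rho}}\le C(\|a\|_{C^\rho})\|a\|_{H^r}$.
\end{itemize}

Given coefficients $\ba=(B,V,c)$ and a pair $Y=(\zeta,\phi)$, let $\omega=\phi-T_B\zeta$ be Alinhac's good unknown. Define $\PP[\ba]Y=(\PP_1,\PP_2)$ by
\[
\PP_1=\Lambda\omega-T_V\zeta_x,\qquad
\PP_2=T_B\PP_1-\Pi(\chi\PP_1)-T_V\omega_x+\partial_xT_c\zeta_x.
\]

\begin{lemma}\label{L-para}
Let $U,U'\in\B_M^{s_0}$, $Y\in X^{s_0}$ and $r\ge s_0$. Then
\begin{align}
\|F(U)-\PP[\ba(U)]U\|_{r-1/2+\delta}&\le C\|U\|_r,\label{para1}\\
\|F'(U)Y-\PP[\ba(U)]Y\|_{(\delta-1)/2}&\le C\|Y\|_0,\label{para2}\\
\|B(U)-B(U')\|_{H^{\delta-1/2}}+\|c(U)-c(U')\|_{H^\delta}&\le C\|U-U'\|_{s_0-3/2}.\label{para3}
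\end{align}
\end{lemma}

\begin{proof}
Write $\sim$ for equality up to $O(\|U\|_r)$ in $H^{r+\delta}$. By \eqref{BV} and \eqref{DN} with $\mu=1+\delta$, we have $B\sim\Hi V_0$, and so $\Hi B+V_0\sim0$. Using (P4),
\[
W\sim\Lambda\psi-\Hi(B\eta_x)-V_0\eta_x\sim\Lambda\psi-\Hi T_B\eta_x-T_{V_0}\eta_x-T_{\eta_x}(\Hi B+V_0).
\]
Since $T_{B_x}$ has order $1/2-\delta$, we have $\Hi T_B\eta_x\sim\Lambda T_B\eta$. Also $\eta\eta_x\sim T_\eta\eta_x$. Thus $F_1\sim\PP_1$.

Now write $\approx$ for equality up to $O(\|U\|_r)$ in $H^{r-1/2+\delta}$. As a function of $(\psi_x,W,\eta_x)$, the term $N$ has gradient $(V_0,-B,-BV_0)$. Hence (P4) gives
\[
-N\approx-T_{V_0}\psi_x+T_BW+T_{BV_0}\eta_x,\quad\eta\psi_x\approx T_\eta\psi_x,\quad\kappa H(\eta)\approx\partial_xT_c\eta_x.
\]
By (P2), $T_BW\approx T_B\PP_1-\gamma T_{B\eta}\eta_x$ and $T_V\omega_x\approx T_V\psi_x-T_{BV}\eta_x$. The terms $g\eta$ and $\gamma\partial_x^{-1}W$ are $\approx0$. Adding up gives $F_2\approx\PP_2$, which proves \eqref{para1}.

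By \eqref{shape}, the components of $F'(U)Y$ are
\begin{align*}
\dot F_1&=G(\eta)(\phi-B\zeta)-\partial_x(V\zeta),\\
\dot F_2&=\Pi\bigl[(B-\chi)\dot F_1-V\phi_x+BV\zeta_x+\partial_x(c\zeta_x)+(\gamma V_0-g)\zeta+\gamma\partial_x^{-1}\dot W\bigr].
\end{align*}
Let $\|Y\|_0=1$, so that $\zeta$ is bounded in $H^{1/2}$ and $\phi$ in $L^2$. By \eqref{DN}, $G(\eta)-\Lambda$ maps $L^2$ to $H^\delta$. By (P3), $(B-T_B)\zeta$ and $(V-T_V)\zeta$ are bounded in $H^{1+\delta/2}$. By (P1), $T_{V_x}\zeta$ is bounded in $H^\delta$. Hence $\dot F_1-\PP_1$ is bounded in $H^{\delta/2}$, while $\dot F_1$ and $\dot W$ are bounded in $H^{-1}$. The last two terms of $\dot F_2$ are then bounded in $L^2$. In the others, (P3) replaces $B,V,BV,c$ by paraproducts with errors bounded in $H^{\delta-1/2}$. Since $T_{BV}\zeta_x-T_V\partial_xT_B\zeta$ is bounded in $H^\delta$, we obtain \eqref{para2}.

Finally, \eqref{shape} and \eqref{DN} give $\|\dot W\|_{H^{\delta-1/2}}\le C\|Y\|_{1/2+\delta}$. The derivative of $B$ is a combination of $\dot W,\phi_x,\zeta_x$, and that of $c$ is a multiple of $\zeta_x$, with coefficients bounded in $H^{1+\delta}$. Integration along the segment from $U$ to $U'$ gives \eqref{para3}.
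\end{proof}

\subsection{The multiplier and the energy inequality}

Let $\mathcal A_K$ be the convex set of real triples $\ba=(B,V,c)$ with
\[
\|B\|_{H^{1+\delta}}+\|V\|_{H^{1+\delta}}+\|c\|_{H^{3/2+\delta}}\le K,\qquad c\ge1/K.
\]
Fix $\sigma\in\R$ and put $\nu=(2\sigma-1)/3$. Choose $\beta\ge4/3$ so that $\frac34\beta c\ge1+|(\sigma+\frac14)c_x|$ on $\mathcal A_K$, and set
\[
b=\exp\bigl(\beta\,\partial_x^{-1}(\chi/\langle\chi\rangle-1)\bigr).
\]
This smooth positive weight decreases outside the damped zone. More precisely,
\begin{equation}\label{escape}
\tfrac34b_x\le-b+C\chi,\qquad\tfrac34(bc)_x-(\sigma+1)bc_x\le-b+C\chi.
\end{equation}
For $0<\mu\le1$ we define the multiplier
\[
\mathsf M=\mu\chi\Lambda^{-1/2}+\mu^2b\Hi.
\]
To $Y=(\zeta,\phi)$ we associate $u=(u_1,u_2)=(\Lambda^{\sigma+1/2}\zeta,\Lambda^\sigma\omega)$. By (P1), $\|u\|_{H^r}$ is comparable to $\|Y\|_{\sigma+r}$ for every $r$. If $u'$ corresponds to $Y'$, set
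\[
Q_\sigma[\ba](Y,Y')=(c^{\nu+1}u_1,u_1')+(c^\nu u_2,u_2')+(\mathsf Mu_1',u_2)+(\mathsf Mu_1,u_2').
\]

\begin{prop}\label{P-mult}
If $\mu$ is small enough, depending on $\sigma$, $K$ and $\chi$, then for all $\ba,\ba'\in\mathcal A_K$ the form $Q=Q_\sigma[\ba]$ satisfies
\begin{gather}
Q(Y,Y)\ge C^{-1}\|Y\|_\sigma^2,\qquad|Q(Y,Y')|\le C\|Y\|_{\sigma+r}\|Y'\|_{\sigma-r}\quad(0\le r\le\tfrac14),\label{Q1}\\
Q(Y,\PP[\ba]Y)\le-C^{-1}\|Y\|_{\sigma+1/4}^2+C\|Y\|_\sigma^2\qquad(Y\in X^{\sigma+3/2}),\label{Q2}\\
Q(Y,Y_{xx})\le-C^{-1}\|Y\|_{\sigma+1}^2+C\|Y\|_\sigma^2\qquad(Y\in X^{\sigma+2}),\label{Q3}
\end{gather}
and
\begin{equation}\label{Q4}
|(Q-Q_\sigma[\ba'])(Y,Y)|\le C\bigl(\|B-B'\|_{H^{\delta-1/2}}+\|c-c'\|_{H^\delta}\bigr)\|Y\|_{\sigma+\frac14}\|Y\|_{\sigma+\frac14-\delta}.
\end{equation}
\end{prop}

\begin{proof}
The bounds \eqref{Q1} hold because $\mathsf M$ has order $0$ and norm $O(\mu)$. In the proof of \eqref{Q2} we take $Y$ smooth, and constants are independent of $\mu$. Put $\mathcal R=\|u\|_{H^{1/4}}\|u\|_{H^{1/4-\delta}}$ and write $\doteq$ for equality up to $O(\mathcal R)$. For operators, $\equiv$ means equality up to order $1/2-\delta$; such errors contribute $O(\mathcal R)$.

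\emph{Step 1: reduction.} Let $u'$ correspond to $Y'=\PP[\ba]Y$. Using $\partial_xT_c\partial_x=-\Lambda T_c\Lambda$ and commuting the powers of $\Lambda$ by (P2), we find
\begin{align*}
u_1'&=\Lambda^{3/2}u_2-T_V\partial_xu_1+e_1,\\
u_2'&=-Lu_1-T_V\partial_xu_2-\Lambda^{1/2}\chi(\Lambda^{1/2}u_2+y)+e_2,
\end{align*}
where
\[
L=T_c\Lambda^{3/2}+(\sigma+1)T_{c_x}\Hi\Lambda^{1/2},\qquad y=-\Lambda^{\sigma-1/2}T_V\zeta_x.
\]
Here $\|y\|_{L^2}\le C\|u\|_{L^2}$ and $\|e\|_{H^{\delta-1/4}}\le C\|u\|_{H^{1/4}}$, so $e$ contributes $O(\mathcal R)$. Every term of $u'$ is $O(\|u\|_{H^{1/4}})$ in $H^{-5/4}$. By (P3), $a-T_a$ maps $H^{1/4-\delta}$ to $H^{5/4}$ when $a\in H^{3/2+\delta}$. We may therefore replace the weights $c^{\nu+1},c^\nu,\chi,b$ in $Q$ by paraproducts.

Put $\mathcal D(f)=\int\chi(\Lambda^{1/2}f)^2\d x$. For $f\in\{u_1,u_2\}$, $a\in H^{3/2+\delta}$ and $\tilde a\in H^{1/2+\delta}$, we have
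\begin{equation}\label{forms}
\begin{gathered}
(T_a\Lambda f,f)\doteq\int a(\Lambda^{1/2}f)^2\d x,\qquad(T_{\tilde a}\Lambda^{1/2}f,f)\doteq\int\tilde a(\Lambda^{1/4}f)^2\d x,\\
(T_a\Hi\Lambda^{3/2}f,f)\doteq\frac34\int a_x(\Lambda^{1/4}f)^2\d x.
\end{gathered}
\end{equation}
The first two relations follow from (P2) and (P3). The third follows from the second, since the sum of $T_a\Hi\Lambda^{3/2}$ and its adjoint is $\equiv-\Hi[\Lambda^{3/2},T_a]\equiv\frac32T_{a_x}\Lambda^{1/2}$.

\emph{Step 2: transport.} With paraproduct weights, $Q$ takes the form $(\mathsf Su,u')$, where $\mathsf S$ has order $0$ and $\mathsf S-\mathsf S^*$ has order $-1$. For $\mathsf T=T_V\partial_x$, rules (P1) and (P2) give $\mathsf T+\mathsf T^*\equiv0$ and $[\mathsf S,\mathsf T]\equiv0$. Hence $(\mathsf Su,\mathsf Tu)\doteq0$.

\emph{Step 3: dispersion.} We insert $(\Lambda^{3/2}u_2,-Lu_1)$ for $u'$. The first two terms of $Q$ contribute $O(\mathcal R)$, because the choice of $\nu$ gives
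\[
\Lambda^{3/2}T_{c^{\nu+1}}-T_{c^\nu}L\equiv\bigl(\tfrac32(\nu+1)-(\sigma+1)\bigr)T_{c^\nu c_x}\Hi\Lambda^{1/2}=0.
\]
Since $\Lambda^{-1/2}T_\chi L\equiv T_{\chi c}\Lambda$, the coefficient of $\mu$ is
\[
\doteq\mathcal D(u_2)-\int\chi c(\Lambda^{1/2}u_1)^2\d x\le\mathcal D(u_2)-K^{-1}\mathcal D(u_1).
\]
Since $\Hi T_bL\equiv T_{bc}\Hi\Lambda^{3/2}-(\sigma+1)T_{bc_x}\Lambda^{1/2}$, the coefficient of $\mu^2$ is
\[
\doteq\int\tfrac34b_x(\Lambda^{1/4}u_2)^2\d x+\int\bigl(\tfrac34(bc)_x-(\sigma+1)bc_x\bigr)(\Lambda^{1/4}u_1)^2\d x.
\]
By \eqref{forms}, $\int\chi(\Lambda^{1/4}f)^2\d x\doteq(\chi\Lambda^{1/2}f,f)\le\mathcal D(f)+C\mathcal R$. So \eqref{escape} bounds the last coefficient by
\[
-(\min b)\|\Lambda^{1/4}u\|_{L^2}^2+C\bigl(\mathcal D(u_1)+\mathcal D(u_2)+\mathcal R\bigr).
\]

\emph{Step 4: damping.} Commuting $\Lambda^{1/2}$ with $T_{c^\nu}$ and $\mathsf M$, we write the remaining contribution as
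\[
-\int\chi\bigl(c^\nu\Lambda^{1/2}u_2+\mu^2b\Hi\Lambda^{1/2}u_1+\tilde y\bigr)(\Lambda^{1/2}u_2+y)\d x,\qquad\|\tilde y\|_{L^2}\le C\|u\|_{L^2}.
\]
As $[\Hi,\chi]$ is smoothing, $\mathcal D(\Hi u_1)\doteq\mathcal D(u_1)$. Let $2c_0>0$ be a lower bound for $c^\nu$ on $\mathcal A_K$. By Young's inequality, this contribution is at most
\[
-c_0\mathcal D(u_2)+C\mu^2\bigl(\mathcal D(u_1)+\mathcal D(u_2)\bigr)+C\mathcal R.
\]

Altogether,
\begin{align*}
Q(Y,\PP[\ba]Y)\le{}&-(c_0-\mu-C\mu^2)\mathcal D(u_2)-(\mu/K-C\mu^2)\mathcal D(u_1)\\
&-\mu^2(\min b)\|\Lambda^{1/4}u\|_{L^2}^2+C\mathcal R.
\end{align*}
We fix $\mu$ so that the first two terms are nonpositive. Interpolation gives $\mathcal R\le\epsilon\|u\|_{H^{1/4}}^2+C_\epsilon\|u\|_{L^2}^2$ for every $\epsilon>0$, and \eqref{Q2} follows.

\emph{Step 5: the other estimates.} For $Y'=Y_{xx}$ we have
\[
u'=u_{xx}+\bigl(0,\Lambda^\sigma(2T_{B_x}\zeta_x+T_{B_{xx}}\zeta)\bigr).
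\]
By (P1) the last term is $O(\|u\|_{H^1})$ in $L^2$. An integration by parts gives $Q(Y,Y_{xx})\le-C^{-1}\|u_x\|_{L^2}^2+C\|u\|_{L^2}\|u\|_{H^1}$, which implies \eqref{Q3}.

For \eqref{Q4}, differentiate along the segment from $\ba$ to $\ba'$. A variation $\dot B\in H^{\delta-1/2}\subset C_*^{\delta-1}$ changes $u_2$ by $-\Lambda^\sigma T_{\dot B}\zeta$. By (P1), its $H^{\delta-1/4}$ norm is at most $C\|\dot B\|_{H^{\delta-1/2}}\|u\|_{H^{1/4}}$. A variation $\dot c$ contributes at most
\[
C\|\dot c\|_{L^{2/(1-2\delta)}}\|u\|_{L^4}\|u\|_{L^{4/(1+4\delta)}}\le C\|\dot c\|_{H^\delta}\mathcal R.\qedhere
\]
\end{proof}

Given $M$, choose $K$ with $\ba(\B_M^{s_0})\subset\mathcal A_K$, and set $\mathcal L_r(U)=Q_r[\ba(U)](U,U)$. This quantity is comparable to $\|U\|_r^2$. To construct solutions, we estimate it along the regularized equation
\begin{equation}\label{viscous}
U_t=F(U)+\epsilon U_{xx},\qquad0\le\epsilon\le1.
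\end{equation}

\begin{lemma}\label{L-apriori}
Let $U$ be a smooth solution of \eqref{viscous} on $[0,T]$, $T\le1$, with values in $\B_M^{s_0}$. Then, with constants independent of $\epsilon$,
\begin{gather}
\frac{\d}{\d t}\mathcal L_r(U)+C^{-1}\|U\|_{r+1/4}^2\le C\mathcal L_r(U)\qquad(r\ge s_0),\label{lyap}\\
\|U(t)\|_r\le C\,t^{1-2r}\sup_{[0,t]}\|U\|_{1/2}\qquad(r\ge1/2).\label{smoothing}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{tame}, $\|U_t\|_{s_0-3/2}\le C+\epsilon\|U\|_{s_0+1/2}$. Proposition~\ref{P-mult}, \eqref{para3}, and \eqref{para1} at the index $r+1/4$ give
\begin{multline*}
\frac{\d}{\d t}\mathcal L_r+C^{-1}\bigl(\|U\|_{r+1/4}^2+\epsilon\|U\|_{r+1}^2\bigr)\\
\le C\|U\|_{r+1/4}\|U\|_{r+1/4-\delta}+C\epsilon\|U\|_{s_0+1/2}\|U\|_{r+1/4}^2.
\end{multline*}
Interpolation between $X^{s_0}$ and $X^{r+1/2}$ bounds the last term by $C\epsilon M\|U\|_{r+1/2}^2$. A further interpolation absorbs both terms and proves \eqref{lyap}.

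For \eqref{smoothing} we use Nash's argument. Let $r\ge s_0$, let $m$ be the supremum in \eqref{smoothing}, and put $\theta=1/(4r-2)$. By interpolation, $\|U\|_{r+1/4}^2\ge m^{-2\theta}\|U\|_r^{2+2\theta}$. So $y=e^{-Ct}\mathcal L_r$ satisfies $y'\le-C^{-1}m^{-2\theta}y^{1+\theta}$, whence $y(t)\le Cm^2t^{-1/\theta}$. The range $1/2\le r<s_0$ follows by interpolation.
\end{proof}

\subsection{The Cauchy problem}

\begin{prop}\label{P-local}
For every $M$ there is $T_M\in(0,1]$ such that each $U_0\in\B_M^s$ is the initial value of a solution on $[0,T_M]$. This solution is smooth for $t>0$, and it satisfies \eqref{smoothing} and $\|U(t)\|_s\le C\|U_0\|_s$. Two solutions with the same initial value coincide.
\end{prop}

\begin{proof}
For $\epsilon>0$, solve \eqref{viscous} with initial value $e^{\epsilon\partial_x^2}U_0\in\B_M^s$. This is a semilinear parabolic problem, since $F$ loses only $3/2$ derivatives. By \eqref{tame} and Duhamel's formula, the solution $U^\epsilon$ exists and is smooth as long as it lies in $\B_{2M}^{s_0}$. During that time, and for $t\le1$, \eqref{lyap} gives $\|U^\epsilon\|_s\le C\|U_0\|_s$. Hence $\|U_t^\epsilon\|_{s-2}\le C$. As $s_0<s$, interpolation yields $\|U^\epsilon(t)-U^\epsilon(0)\|_{s_0}\le Ct^\theta$ for some $\theta>0$. So $U^\epsilon$ stays in $\B_{2M}^{s_0}$ up to a time $T_M$ independent of $\epsilon$.

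By \eqref{smoothing} and the Arzel\`a--Ascoli theorem, a subsequence converges in $C([0,T_M];X^{s_0})$, and in $C([t_0,T_M];X^r)$ for all $t_0>0$ and all $r$. The limit $U$ solves \eqref{system}, satisfies the stated estimates, and obeys $\mathcal L_s(U(t))\le e^{Ct}\mathcal L_s(U_0)$. As $t\to0$, $U(t)\rightharpoonup U_0$ in $X^s$ and $\ba(U(t))\to\ba(U_0)$ in $L^\infty$. Therefore
\[
\limsup_{t\to0}Q_s[\ba(U_0)](U(t),U(t))\le Q_s[\ba(U_0)](U_0,U_0).
\]
This form defines an equivalent Hilbert norm on $X^s$, so $U(t)\to U_0$ strongly.

For uniqueness, let $U$ and $U+Y$ be solutions with $Y(0)=0$. On a compact time interval they lie in some $\B_M^s$ and are $C^1$ with values in $X^{s-3/2}$. Put $\bar\ba=\int_0^1\ba(U+\lambda Y)\d\lambda$. The operator $\PP[\ba]$ is affine in $\ba$, except for the terms
\[
-T_B\Lambda T_B\zeta-T_BT_V\zeta_x+T_V\partial_xT_B\zeta
\]
in $\PP_2$. These map $H^{1/2}$ to $H^{-1/2}$, with locally Lipschitz dependence on $(B,V)\in L^\infty$. Since $Y_t=\int_0^1F'(U+\lambda Y)Y\d\lambda$, \eqref{para2} gives
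\[
Y_t=\PP[\bar\ba]Y+e+e',\qquad\|e\|_{(\delta-1)/2}\le C\|Y\|_0,\quad\|e'\|_{-1/2}\le C\|Y\|_s\|Y\|_0.
\]
We apply Proposition~\ref{P-mult} with $\sigma=-1/4$. By \eqref{para3} and \eqref{Q4}, the function $Q_{-1/4}[\bar\ba](Y,Y)$ is Lipschitz in time, and almost everywhere
\[
\frac{\d}{\d t}Q_{-1/4}[\bar\ba](Y,Y)\le-\bigl(C^{-1}-C\|Y\|_s\bigr)\|Y\|_0^2+C\|Y\|_{-1/4}^2.
\]
The bracket is positive for small $t$, so $Y=0$ there by Gronwall's lemma. A continuation argument finishes the proof.
\end{proof}

Thus every solution is smooth after its initial time and satisfies \eqref{balance}. Moreover, a solution that lies in $\B_M^s$ on $[t-1,t]$ obeys
\begin{equation}\label{allnorms}
\|U(t)\|_r\le C_{r,M}\qquad\text{for every }r.
\end{equation}

\section{Unique continuation and steady waves}\label{S-UC}

\subsection{Unique continuation for the nonlinear equations}

On a part of the surface that does not move, the tangential velocity solves a forced Burgers equation. We continue this equation analytically down to the bed, where periodicity forces the solution to be stationary. We repeatedly use that a holomorphic function which extends continuously by zero to a smooth boundary arc vanishes identically.

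\begin{prop}\label{P-UC}
Let $U$ be a solution on $\R$ that lies in $\B_M^s$ and satisfies $\chi\eta_t=0$. Then $U$ is a steady wave.
\end{prop}

\begin{proof}
By \eqref{allnorms}, $U$ is smooth with bounded derivatives. We have $P_{\rm ext}=0$, and the arc $\Gamma$ of the surface above some open interval $J$ does not move. Let $z=x+iy\in\mathbb C/2\pi\mathbb Z$, and let $\Sigma$ be the bed. The function $w=\Phi_x-i\Phi_y$ is holomorphic in $z$. On $\Sigma$ it is real and has zero mean. By reflection it is holomorphic, at every time, in the fixed connected set
\[
\Omega=\{|y+h|<1/M\}\cup\{x\in J,\ -h<y<\eta(x)\}.
\]

Let $\tau\in\mathbb C$ be the unit tangent to $\Gamma$, so that the derivative in arc length is $\tau\partial_z$. On $\Gamma$ the velocity is $q\tau$, where $q=\tau(w-\gamma\eta)$ is real. Put $R=g\eta-\kappa H(\eta)$, which is independent of $t$ on $\Gamma$. The tangential component of Euler's equation says that $-q_t$ is the arc length derivative of $q^2/2+R$. Since $w_t$ has zero integral over $\Sigma$, it has a single-valued primitive in $\Omega$. Hence there is a bounded function $E(t,z)$, holomorphic in $z\in\Omega$, such that
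\begin{equation}\label{Edef}
E_z=-w_t\ \text{ in }\Omega,\qquad E=\tfrac12\tau^2(w-\gamma\eta)^2+R\ \text{ on }\Gamma.
\end{equation}
As $w_t$ is real on $\Sigma$, the imaginary part of $E$ on $\Sigma$ is a bounded function $m(t)$ of time only. In Steps 1--3 we suppose that $w_t\not\equiv0$ and reach a contradiction.

\emph{Step 1: continuation of the Bernoulli relation.} The function $w_t$ is nonzero at some point of $\R\times\Gamma$. After shrinking $J$, we can choose three times at which the values of $w$ are pairwise distinct at every point of $\Gamma$. Solving a Vandermonde system gives meromorphic functions $a_0,a_1,a_2$ on $\Omega$, smooth up to $\Gamma$, such that
\begin{equation}\label{quadratic}
E(t,z)=a_2(z)w^2+a_1(z)w+a_0(z)
\end{equation}
at those three times. On $\Gamma$ they are the coefficients of the polynomial in \eqref{Edef}. Hence \eqref{quadratic} holds for all $t$ on $\Gamma$, and therefore in $\Omega$.

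The formula $R=a_0-a_1^2/(4a_2)$ extends $R$ meromorphically to $\Omega$, and $\tau^2=2a_2$ extends $\tau$ holomorphically near $\Gamma$. On $\Gamma$ the curvature is $-i\tau_z$, and the arc length derivative of $\eta$ is $(\tau-\tau^{-1})/(2i)$. Thus, on $\Gamma$ and hence near it,
\begin{equation}\label{ode}
R_z=\frac g{2i}(1-\tau^{-2})+i\kappa\tau_{zz}.
\end{equation}
The quotient $\tau_{zz}/\tau$ is a rational function of $a_2,a_2',a_2''$, so it is meromorphic in $\Omega$. If it is not identically zero, \eqref{ode} expresses $\tau$ as a meromorphic function in $\Omega$. Otherwise $a_2$ is a periodic polynomial, and $\tau$ is constant. In both cases $\tau$ and $q=\tau(w+a_1/(2a_2))$ are meromorphic in $\Omega$. They satisfy \eqref{ode} and
\begin{equation}\label{qE}
q^2=2(E-R),\qquad q_t=\tau w_t.
\end{equation}

If $\tau$ had a zero of order $n$, then $R$, and so $q^2$, would have a pole of odd order $2n-1$. Hence $\tau$ has no zeros. It follows from \eqref{ode} and \eqref{qE} that $R$ and $q$ are regular wherever $\tau$ is. At a pole of $\tau$ of order $n$, the function $R$ has a pole of order $n+1$, and $q$ has a pole of order $(n+1)/2$.

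\emph{Step 2: $m$ is constant.} Let $b_j$ be the meromorphic function in the strip $|y+h|<1/M$ that equals $\operatorname{Im}a_j$ on $\Sigma$. By \eqref{quadratic},
\begin{equation}\label{imag}
m(t)=b_2w^2+b_1w+b_0
\end{equation}
on $\Sigma$, hence in the strip. With $\xi=2b_2w+b_1$, $\beta_0=b_1^2-4b_0b_2$ and $\beta_1=4b_2$, this gives
\[
m'=\xi w_t,\qquad\xi^2=\beta_0(z)+\beta_1(z)m.
\]
Suppose that $m$ is not constant, and let $I$ be a maximal open interval on which $m'\ne0$.

Assume first that $\beta_0$ and $\beta_1$ are linearly independent. Then $w=(\xi-b_1)/(2b_2)$, and \eqref{quadratic} becomes $E=A_0+A_1m+A_2\xi$ with meromorphic $A_j(z)$. Hence
\[
m'=-\xi E_z=p_1(z,m)\xi+p_0(z,m),
\]
where $p_0$ and $p_1$ are affine in $m$. Choose two points $z_1,z_2$ at which all coefficients are regular, $\beta_1\neq0$, and $\beta_0/\beta_1$ takes different values. Equate the two expressions for $m'$, and continue analytically in $m$ around the branch point of $\xi$ at $z_1$. This changes the sign of only one square root, so $p_1(z_1,\cdot)=0$. Thus $m'$ is an affine function of $m$, and $m'=C_1e^{C_2t}$ on $I$ with real constants and $C_1\ne0$. By maximality $I=\R$. Then $m$ is unbounded, which is impossible.

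Assume next that $\beta_0$ and $\beta_1$ are linearly dependent. Then the functions $w_t(t,\cdot)=m'/\xi$, $t\in I$, are all proportional. Fix $t_0\in I$ and put $f=w_t(t_0,\cdot)$, so that $w=w(t_0,\cdot)+\lambda(t)f$ with $\lambda'(t_0)=1$. By \eqref{quadratic}, $E$ is a quadratic polynomial in $\lambda$ with leading coefficient $\tau^2f^2/2$. Evaluating $E_z=-\lambda'f$ at three values of $\lambda$ gives
\begin{equation}\label{orders}
(\tau^2f^2)_z=C_3f
\end{equation}
for a constant $C_3$. Being real with zero mean on $\Sigma$, the function $f$ vanishes at some $z_0\in\Sigma$, say to order $k$. But $E_t(t_0,\cdot)=q\tau f$ is finite and nonzero at $z_0$, since its imaginary part there is $m'(t_0)$. So $\tau$ has a pole of some order $n$ at $z_0$, and $k=n+(n+1)/2$. Then $\tau^2f^2$ vanishes to order $n+1$, and its derivative vanishes to order exactly $n<k$. This contradicts \eqref{orders}.

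\emph{Step 3: Burgers' equation on the bed.} As $m$ is constant, \eqref{imag} at the three chosen times gives $b_2=b_1=0$ and $b_0=m$. Hence $\tau^2$ and $R_z$ are real on $\Sigma$. By analyticity, $\tau$ is real on all of $\Sigma$ or purely imaginary on all of $\Sigma$. In the second case the imaginary part of \eqref{ode} gives $\tau^2=1$, which is absurd. In the first case the right side of \eqref{ode} is purely imaginary, so $R$ is constant and $\tau$ has no poles. Then $\tau$ and $q$ are smooth and real on $\Sigma$, $\tau$ does not vanish, and \eqref{Edef} and \eqref{qE} give
\[
q_t+q\,\tau q_x=0\qquad\text{on }\R\times\Sigma.
\]
In the variable $\int\d x/\tau$ this is Burgers' equation on a circle. A solution that is smooth for all time is constant, since otherwise two characteristics would cross. Hence $w_t=0$ on $\Sigma$ and so in $\Omega$, a contradiction.

\emph{Step 4: conclusion.} We have shown that $w_t=0$ in $\Omega$, and hence in the whole fluid. Euler's equation gives $\nabla P_t=0$. Since $P_t=0$ on $\Gamma$, we get $P_t=0$ everywhere. Differentiating $P(t,x,\eta)=-\kappa H(\eta)$ in time yields
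\[
\partial_x(c\,\partial_x\eta_t)+P_y|_{y=\eta}\,\eta_t=0.
\]
This is a linear ordinary differential equation in $x$, and $\eta_t$ vanishes on $J$. So $\eta_t=0$ on $\T$, and then $\psi_{tx}=0$.
\end{proof}

\subsection{Steady waves}

The equation $F(U)=0$ is equivalent to
\begin{equation}\label{steady}
G(\eta)\psi=-\gamma\eta\eta_x,\qquad\Pi\Bigl[g\eta-\kappa H(\eta)+N(\eta)\psi-\gamma\eta\psi_x+\frac{\gamma^2}2\eta^2\Bigr]=0.
\end{equation}
The next two lemmas show that, for large $|\gamma|$, its smallest nonzero solutions have size $\gamma^{-2}$.

\begin{lemma}\label{L-nosteady}
There is $c_M>0$, depending only on $M,g,\kappa,h$, such that $U=0$ is the only steady wave in $\B_M^s$ with $\gamma^2\|\eta\|_{L^\infty}\le c_M$.
\end{lemma}

\begin{proof}
All constants in this proof are independent of $\gamma$. By \eqref{DN} with $(r,\mu)=(2,0)$ and \eqref{variational},
\[
\|\psi_x\|_{L^2}\le C(\|W\|_{L^2}+\|\psi\|_{L^2})\le C\|W\|_{L^2}\le C|\gamma|\|\eta\|_{H^1}.
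\]
So the last three terms in the bracket of \eqref{steady} have $L^1$ norm at most $C\gamma^2\|\eta\|_{H^1}^2$. Pairing that equation with $\eta$ gives $\|\eta\|_{H^1}^2\le C\gamma^2\|\eta\|_{L^\infty}\|\eta\|_{H^1}^2$. For small $c_M$ this forces $\eta=0$, and then $\psi=0$.
\end{proof}

\begin{lemma}\label{L-steady}
For all large $|\gamma|$ there is a steady wave $U_\gamma$ such that $\gamma^2U_\gamma\to(\zeta,0)$ in $X^s$ as $|\gamma|\to\infty$, with $\zeta\ne0$. Moreover, $\E(U_\gamma)>0$.
\end{lemma}

\begin{proof}
Put $\epsilon=\gamma^{-2}$, $\eta=\epsilon\zeta$ and $\psi=\gamma^{-3}\phi$, with $\zeta$ even and $\phi$ odd. Then \eqref{steady} becomes
\begin{gather*}
G(\epsilon\zeta)\phi+\zeta\zeta'=0,\\
\Pi\Bigl[g\zeta-\kappa\Bigl(\frac{\zeta'}{\sqrt{1+\epsilon^2\zeta'^2}}\Bigr)'+\frac{\zeta^2}2-\epsilon\zeta\phi'+\epsilon^2N(\epsilon\zeta)\phi\Bigr]=0.
\end{gather*}
This system is smooth in $(\epsilon,\zeta,\phi)$ near $\epsilon=0$. Its first equation is odd and its second is even. At $\epsilon=0$ the second is the equation of cnoidal waves,
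\begin{equation}\label{cnoidal}
\kappa\zeta''=g\zeta+\tfrac12\zeta^2-k,\qquad k=\tfrac12\langle\zeta^2\rangle.
\end{equation}
To find a smooth solution $\zeta\ne0$, minimize $\langle g\zeta^2+\kappa\zeta'^2\rangle$ over even $\zeta\in H^1_0$ with $\langle\zeta^3\rangle=-1$, and rescale the minimizer. The first equation then determines $\phi$.

Let $L=-\kappa\partial_x^2+g+\zeta$. By the implicit function theorem and the Fredholm alternative, it suffices to show that $\Pi L$ is injective on even functions of zero mean. Let $y$ be such a function with $Ly=\beta$ constant. Then $\langle yLf\rangle=\beta\langle f\rangle$ for all smooth periodic $f$. From \eqref{cnoidal} we get $L\zeta'=0$ and
\begin{gather*}
L1=g+\zeta,\qquad L\zeta=k+\tfrac12\zeta^2,\qquad L\zeta''=-\zeta'^2,\\
L(\zeta'\partial_x^{-1}\zeta)=-\kappa(\zeta'^2+2\zeta\zeta'').
\end{gather*}
Since $\langle\zeta'\partial_x^{-1}\zeta\rangle=-2k$, these identities give in turn
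\[
\langle\zeta y\rangle=\beta,\quad\langle\zeta^2y\rangle=0,\quad\langle\zeta'^2y\rangle=0,\quad\kappa\langle\zeta\zeta''y\rangle=k\beta.
\]
The first integral $\kappa\zeta'^2=g\zeta^2+\zeta^3/3-2k\zeta+{\rm const}$ now yields $\langle\zeta^3y\rangle=6k\beta$. Multiplying \eqref{cnoidal} by $\zeta y$ then gives $\kappa\langle\zeta\zeta''y\rangle=2k\beta$. Hence $\beta=0$. The Wronskian $\zeta''y-\zeta'y'$ is therefore constant, and its mean $2\langle\zeta''y\rangle$ vanishes by \eqref{cnoidal}. So $y$ is a multiple of the odd function $\zeta'$, and $y=0$.

Finally, \eqref{cnoidal} shows that $\gamma^4\E(U_\gamma)\to\frac16\int_\T(g\zeta^2+\kappa\zeta'^2)\d x>0$.
\end{proof}

\section{Exponential decay}\label{S-decay}

\subsection{The linearized equations}

Let $A=F'(0)$, that is,
\[
A(\eta,\psi)=\bigl(G_0\psi,\ -(g-\kappa\partial_x^2)\eta+\gamma\partial_x^{-1}G_0\psi-\Pi(\chi G_0\psi)\bigr).
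\]
We regard $A$ as an operator on the complexification of $X^{1/2}$ with domain $X^2$. We use the equivalent Hilbert norm $\|U\|_E^2=((g-\kappa\partial_x^2)\eta,\eta)+(G_0\psi,\psi)$, for which
\begin{equation}\label{dissipative}
\operatorname{Re}(AU,U)_E=-\int_\T\chi|G_0\psi|^2\d x.
\end{equation}
Without the term in $\chi$, $A$ is a skew-adjoint Fourier multiplier. That term is dissipative and maps $X^{3/2}$ to $X^{1/2}$, so it has relative bound zero. Hence $A$ generates a contraction semigroup \cite[Theorem~III.2.7]{EN00}.

Fix $M_0=1+2/h$, so that $\B^s_{M_0}$ is a neighborhood of $0$, and put $T_0=T_{M_0}$. Since $F$ is smooth, $\|F(U)-AU\|_{1/2}\le C\|U\|_s^2$ on $\B^s_{M_0}$. Solutions in this set therefore satisfy
\begin{equation}\label{duhamel}
\|U(t)-e^{(t-t_0)A}U(t_0)\|_{1/2}\le C\int_{t_0}^t\|e^{(t-t')A}\|\,\|U(t')\|_s^2\d t'.
\end{equation}

\begin{prop}\label{P-linear}
The spectrum of $A$ is nonempty. It consists of eigenvalues of finite multiplicity, and only finitely many lie in any right half-plane. Their largest real part $-\alpha$ is negative. Let $d+1$ be the size of the largest Jordan block with $\operatorname{Re}\lambda=-\alpha$, and set $\varrho(t)=(1+t)^de^{-\alpha t}$. Then $\|e^{tA}\|\le C\varrho(t)$, and there is a smooth real $Y_*$ such that $\|e^{tA}Y_*\|_{1/2}\ge\varrho(t)$ for all $t\ge0$.
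\end{prop}

\begin{proof}
Let $Y$ be smooth and real, and let $U^\epsilon$ be the solution of \eqref{system} with initial value $\epsilon Y$. By Proposition~\ref{P-local} and \eqref{duhamel}, $U^\epsilon/\epsilon\to e^{tA}Y$ in $C([0,T_0];X^{1/2})$. So \eqref{smoothing} gives $\|e^{tA}Y\|_r\le Ct^{1-2r}\|Y\|_{1/2}$ for $0<t\le T_0$. Thus $e^{tA}$ is compact for $t>0$, and generalized eigenvectors are smooth.

For a compact semigroup, the spectrum of the generator consists of eigenvalues of finite multiplicity, finitely many in each half-plane $\operatorname{Re}\lambda\ge-a$. The semigroup is $O(e^{-at})$ on the spectral complement of these \cite[Section~V.3]{EN00}.

The operator $A:X^2\to X^{1/2}$ is invertible, as one sees by solving first for $\psi$ and then for $\eta$. Its inverse is of trace class, since $\sum_{j\ne0}|j|^{-3/2}<\infty$. By \eqref{dissipative}, $\operatorname{Re}\operatorname{tr}A^{-1}<0$. By Lidskii's theorem \cite{Simon05} the trace is the sum of the eigenvalues, so the spectrum of $A$ is not empty.

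We exclude imaginary eigenvalues as in \cite[Section~4.2]{DZ26}. Suppose that $AU=\lambda U$ with $\lambda\in i\R\setminus\{0\}$. By \eqref{dissipative}, $\chi G_0\psi=0$. On an interval where $\chi>0$ we get $G_0\psi=\eta=0$, and then $\psi_x=0$ from the second equation. The gradient of the harmonic extension of $\psi$ vanishes on a boundary segment, so $\psi=0$ and $\eta=0$. Hence $\alpha>0$, and $\|e^{tA}\|\le C\varrho(t)$.

Finally, take an eigenvalue $\lambda$ with $\operatorname{Re}\lambda=-\alpha$ and a generalized eigenvector $Y$ with $(A-\lambda)^dY\ne0$, chosen real if $\lambda$ is real. Then $\|e^{tA}Y\|_{1/2}\ge C^{-1}\varrho(t)$. The spectral projection at $\lambda$ maps $\operatorname{Re}Y$ to $Y$ or $Y/2$. So a multiple of $\operatorname{Re}Y$ serves as $Y_*$.
\end{proof}

\subsection{Global existence and decay for small data}

We come to the first main result.

\begin{theorem}\label{Thm-small}
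Let $g,\kappa,h>0$, $\gamma\in\R$ and $s>2$, and let $\chi$ be as in \eqref{feedback}. There is $\varepsilon_*>0$ such that every $U_0\in X^s$ with $\|U_0\|_s\le\varepsilon_*$ is the initial value of a unique solution $U\in C([0,\infty);X^s)$. This solution is smooth for $t>0$ and satisfies
\begin{equation}\label{main1}
\|U(t)\|_s\le C\varrho(t)\|U(0)\|_s,\qquad\E(t)\le C\varrho(t)^2\E(0),
\end{equation}
where $\varrho(t)=(1+t)^de^{-\alpha t}$ is given by Proposition~\ref{P-linear}. Moreover, for every $r\ge1/2$,
\begin{equation}\label{main2}
\|U(t)\|_r\le C_r(1+t^{1-2r})\varrho(t)\|U_0\|_{1/2},\qquad t>0.
\end{equation}
The rate is optimal: there are arbitrarily small smooth data for which $\E(t)\ge C^{-1}\varrho(t)^2\E(0)>0$ for all $t\ge0$.
\end{theorem}

\begin{proof}
By Proposition~\ref{P-local} there is $\varepsilon_1>0$ such that, if $\|U_0\|_s\le\varepsilon_1$, the solution exists on $[0,T_0]$, lies in $\B^s_{M_0}$ and satisfies \eqref{coercive}. As the energy does not increase, \eqref{smoothing} gives
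\begin{equation}\label{step}
\|U(t)\|_r\le C_rt^{1-2r}\E(0)^{1/2},\qquad0<t\le T_0.
\end{equation}
Choose $\varepsilon_*$ so that $\|U(t)\|_s\le\varepsilon_1$ on $[0,T_0]$ and $C_sT_0^{1-2s}\E(0)^{1/2}\le\varepsilon_1$. Whenever $\|U(t)\|_s\le\varepsilon_1$, we can restart at time $t$. Since $\E(t)\le\E(0)$, \eqref{step} then gives $\|U(t+T_0)\|_s\le\varepsilon_1$. By induction the solution is global and stays in this ball, and
\begin{equation}\label{shift}
\|U(t+T_0)\|_r\le C_r\|U(t)\|_{1/2},\qquad t\ge0.
\end{equation}

Let $y(T)=\sup_{T_0\le t\le T}\|U(t)\|_s/\varrho(t)$. Note that
\begin{equation}\label{convolution}
\int_0^t\varrho(t-t')\varrho(t')^2\d t'\le C\varrho(t).
\end{equation}
Using the monotonicity of the energy on $[0,T_0]$, and \eqref{duhamel} with $t_0=T_0$ afterwards, we obtain
\[
\|U(t)\|_{1/2}\le C\varrho(t)\bigl(\|U_0\|_{1/2}+y(T)^2\bigr),\qquad0\le t\le T.
\]
By \eqref{shift}, $y(T)\le C(\|U_0\|_{1/2}+y(T)^2)$ and $y(T_0)\le C\|U_0\|_{1/2}$. Since $y$ is continuous, it follows that $y\le2C\|U_0\|_{1/2}$ if $\varepsilon_*$ is small. Hence $\|U(t)\|_{1/2}\le C\varrho(t)\|U_0\|_{1/2}$ for all $t$. Together with \eqref{step} and \eqref{shift}, this proves \eqref{main2}. Then \eqref{main1} follows from \eqref{coercive} and Proposition~\ref{P-local}.

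For the optimality, take $U_0=\epsilon Y_*$. By \eqref{duhamel}, \eqref{main1} and \eqref{convolution}, $\|U(t)\|_{1/2}\ge(\epsilon-C\epsilon^2)\varrho(t)$ for all $t\ge0$. We conclude with \eqref{coercive}.
\end{proof}

\subsection{Decay without smallness}

\begin{lemma}\label{L-compact}
Let $U^n$ be solutions with values in $\B_M^s$ on $[-t_n-1,t_n]$, where $t_n\to\infty$. Suppose that $\int_{-t_n}^{t_n}\int_\T\chi(\eta_t^n)^2\d x\d t\to0$. Then a subsequence of $U^n(0)$ converges in every $X^r$ to a steady wave.
\end{lemma}

\begin{proof}
By \eqref{allnorms} and \eqref{tame}, $U^n$ and $U^n_t$ are bounded in every $X^r$ on $[-t_n,t_n]$. A subsequence converges in every $X^r$, locally uniformly in time. The limit is a solution on $\R$ with values in $\B^s_M$ and with $\chi\eta_t=0$. It is steady by Proposition~\ref{P-UC}.
\end{proof}

The second main result describes all bounded solutions.

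\begin{theorem}\label{Thm-large}
Let $g,\kappa,h,\gamma,s,\chi$ be as in Theorem~\ref{Thm-small}, and let $M\ge1/h$ be arbitrary.
\begin{itemize}
\item[(i)] If a solution lies in $\B_M^s$ for all $t\ge0$, then its distance to $\mathcal S$ tends to zero in every $X^r$ as $t\to\infty$.
\item[(ii)] Let $\mathcal C\subset\B_M^s$ be closed in $X^s$. There is a constant $C$ such that $\|U(t)\|_s\le C\varrho(t)\|U(0)\|_s$ for all $t\ge0$ and all solutions lying in $\mathcal C$ on $[0,t]$ if and only if $\mathcal C$ contains no nonzero steady wave.
\item[(iii)] There is $c_M>0$, independent of $\gamma$ and $\chi$, with the following property. Every solution that satisfies
\[
U\in\B_M^s,\qquad\gamma^2\|\eta\|_{L^\infty}\le c_M\qquad\text{on }[0,T]
\]
obeys both estimates in \eqref{main1} on $[0,T]$, with $C$ independent of $T$ and of the solution. In particular, no smallness is needed if $\gamma=0$.
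\end{itemize}
\end{theorem}

\begin{proof}
The energy is bounded on $\B_M^s$. By \eqref{balance}, the total dissipation of a solution in this set is at most a constant $C_M$. For (i), let $T_n\to\infty$ and apply Lemma~\ref{L-compact} to $U(T_n+\cdot)$ with $t_n=T_n/2$.

In (ii) the condition is clearly necessary. Suppose that it holds. We claim that there is $T_1$ such that every solution lying in $\mathcal C$ on $[0,T_1]$ satisfies $\|U(t_1)\|_s\le\varepsilon_*$ at some time $t_1\le T_1$. Otherwise, for each $n$ there is a solution in $\mathcal C$ on $[0,1+2n^2]$ with $\|U\|_s>\varepsilon_*$ throughout. Divide $[1,1+2n^2]$ into $n$ intervals of length $2n$. On one of them the dissipation is at most $C_M/n$. After translating its midpoint to $0$, Lemma~\ref{L-compact} gives a steady wave in $\mathcal C$ of norm at least $\varepsilon_*$. This contradiction proves the claim.

If $\|U(0)\|_s\le\varepsilon_*$, the estimate in (ii) is \eqref{main1}. Otherwise, $\|U(t)\|_s\le(M/\varepsilon_*)\|U(0)\|_s$, which suffices for $t\le T_1$. For $t>T_1$, apply Theorem~\ref{Thm-small} from the time $t_1$ and use $\varrho(t-t_1)\le C\varrho(t)$.

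For (iii), take the smaller of the constants in Lemmas~\ref{L-coercive} and~\ref{L-nosteady}. Part (ii) gives the first estimate in \eqref{main1}. The energy is nonnegative and does not increase, which gives the second estimate for $t\le T_1$. For $t>T_1$ it follows from Theorem~\ref{Thm-small} and $\E(t_1)\le\E(0)$.
\end{proof}

\begin{remark}
Consider the supremum of the radii $\varepsilon$ such that the energy decays exponentially, uniformly over all solutions that remain in the ball $\|U\|_s\le\varepsilon$. This is the best possible smallness constant in \cite[Theorem~4.11]{DZ26}. Theorem~\ref{Thm-large}{\rm(iii)} with $M=M_0$ and Lemma~\ref{L-steady} show that, for large $|\gamma|$, it lies between $c\gamma^{-2}$ and $C\gamma^{-2}$, with constants independent of $\chi$.
\end{remark}

\begin{remark}
Theorem~\ref{Thm-large} assumes a bound on the solution, and we do not claim global existence for large data. Our constants are not explicit, unlike those of \cite{Alazard17}, and we do not track the dependence on $\gamma$ of the number $\varepsilon_*$ in Theorem~\ref{Thm-small}.
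\end{remark}

\end{document}
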